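\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Noether's Problem and Commuting Tuples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent Abstract.
Let $G$ be a finite group and $\C(G)=\C(x_g: g\in G)^G$ be the fixed field of its regular representation. The torsion order $\Tor(G)$ of $\C(G)$ equals $1$ if this field is stably rational or retract rational, and it divides the degree of every unirational parametrization. Using alternating functions on commuting $t$-tuples of $G$ and Morava $E$-theory of height $t$, we obtain a criterion for a prime to divide $\Tor(G)$.
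Theorem. For almost all finite groups $G$, the integer $\Tor(G)$ is even. For any prime $p$, it is divisible by $p$ for almost all groups of order $p^n$.

\section{Introduction}\label{se1}

Let $K$ be a field and $G$ be a finite group acting on the rational function field $K(x_g:g\in G)$ by $h\cdot x_g=x_{hg}$. Noether's problem asks whether the fixed field $K(G)$ is rational over $K$.

Hoshi and Kang \cite{HK} proved that a twisted action of $S_n$ has a rational fixed field when $n\le 5$. They pointed to Noether's problem for $A_n$ as the difficulty in going further. That problem has now been solved.

\begin{theorem}[Scavia, Tschinkel and Zhang \cite{STZ}]
For any field $K$ and any $n$, the fields $K(x_1,\ldots,x_n)^{A_n}$ and $K(A_n)$ are rational over $K$.
\end{theorem}

We ask how much of this survives for a typical finite group, and we consider a much weaker property than rationality. Let $X$ be a smooth projective complex variety with function field $F=\C(G)$, let $\delta\in X(F)$ be the generic point, and let $x_0\in X(\C)$. The \emph{torsion order} $\Tor(G)$ is the order of $\delta-x_0$ in $CH_0(X_F)$. It is a stable birational invariant, and it divides the degree of every generically finite dominant rational map from a projective space to $X$ \cite{CL}. It equals $1$ if and only if $X$ has a decomposition of the diagonal in the sense used by Voisin \cite{Vo}. We have
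\[
\text{rational}\ \Rightarrow\ \text{stably rational}\ \Rightarrow\ \text{retract rational}\ \Rightarrow\ \Tor(G)=1 .
\]

Saltman \cite{Sa2} found the first groups with $\Tor(G)\neq1$, by means of the unramified Brauer group. Bogomolov \cite{Bo} described this Brauer group in terms of commuting pairs in $G$ (see also \cite{HKK}), and Peyre \cite{Pe} gave examples with unramified cohomology in degree three. These groups are defined by specially chosen relations. Our main result is that even the last property in the chain above almost never holds. Groups are counted up to isomorphism.

\begin{theorem}\label{thmain}
{\rm (i)} Let $p$ be any prime. The proportion of groups $G$ of order $p^n$ with $p\mid\Tor(G)$ tends to $1$ as $n\to\infty$.

{\rm (ii)} The proportion of groups $G$ of order at most $N$ with $\Tor(G)$ even tends to $1$ as $N\to\infty$.
\end{theorem}

Thus, for almost all finite groups, no extension of $\C(G)$ of odd degree is rational over $\C$, and the same is true after adjoining any number of variables. A fortiori these groups have no generic Galois extension over $\mathbb{Q}$ or over $\C$ \cite{Sa1}.

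The phenomenon is not tied to the proportions between generators and relations that dominate the count. Let $\mathcal F_d$ be the largest $d$-generator $p$-group whose Frattini subgroup $\Phi_d$ is central and elementary abelian; $\Phi_d$ has rank $\binom{d+1}{2}$. For a surjective linear map $\beta:\Phi_d\to\F_p^k$ define $G_\beta:=\mathcal F_d/\ker\beta$, a group of order $p^{d+k}$.

\begin{theorem}\label{thrandom}
Fix a prime $p$, an integer $t\ge3$ and real numbers $\varepsilon, C>0$. Suppose that
\begin{align}
(t-1+\varepsilon)k\ \le\ 2d\ \le\ tk+C, \label{range}
\end{align}
and choose $\beta$ uniformly at random. Then $p\mid\Tor(G_\beta)$ with probability tending to $1$ as $d\to\infty$.
\end{theorem}

This covers every limit $k/d\to\rho\in(0,1)$ with $2/\rho\notin\Z$. Theorem \ref{thmain} will come from the case $t=4$, $d=2k+O(1)$.

Both theorems rest on an obstruction which is available for every $t\ge2$. By a \emph{$t$-form} on a finite group $G$ we mean a function $f(g_1,\ldots,g_t)\in\F_p$ of pairwise commuting elements of $G$ which is alternating, is invariant under simultaneous conjugation, and is in each variable a homomorphism on the centralizer of the other variables. We call $f$ \emph{admissible} if, for each $g\in G$, there is an element $\xi_g\in\bigwedge^{t-1}\Hom(C_G(g),\F_p)$ such that
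\begin{align}
f(g,g_2,\ldots,g_t)=\xi_g(g_2,\ldots,g_t)\label{adm}
\end{align}
for all pairwise commuting $g_2,\ldots,g_t\in C_G(g)$.

Let $E$ be Morava $E$-theory of height $t$ at $p$. An element $w\in E^0(K(\F_p,t))$ defines an operation $w:H^t(-,\F_p)\to E^0(-)$. Write $\Lambda_a:=(\Z/p^a)^t$, with standard basis $e_1,\ldots,e_t$, and let $\theta\in H^t(\Lambda_a,\F_p)$ be the product of the $t$ coordinate characters.

\begin{theorem}\label{thobs}
Let $G$ be a finite group with $p\nmid\Tor(G)$, let $f$ be an admissible $t$-form on $G$ with $t\ge2$, and let $w\in E^0(K(\F_p,t))$. Then there is an element $x\in E^0(BG)$ such that
\[
\iota^*x=w\bigl(f(\iota e_1,\ldots,\iota e_t)\,\theta\bigr)
\]
for every $a\ge1$ and every homomorphism $\iota:\Lambda_a\to G$.
\end{theorem}

Theorem \ref{thobs} will be proved in Section \ref{se2}. We do not construct an unramified cohomology class. We show instead that a reciprocity law, of the kind found by Parshin and Kato \cite{Ka}, turns a decomposition of the diagonal into a Galois cohomology class whose iterated residues are given by $f$. This use of zero-cycles follows Merkurjev \cite{Me}. The class is then carried to $BG$ by a push-forward for orbifolds, as in the work of Cheng \cite{Ch} and of Abouzaid and Blumberg \cite{AB}. For other applications of generalized cohomology to birational invariants, see \cite{BO} and \cite{Er}.

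In Section \ref{se3} we deduce Theorem \ref{thrandom} by counting. A random group carries exponentially many admissible forms, whereas its cohomology in bounded degrees has only polynomial dimension. Section \ref{se4} passes from random groups to isomorphism classes, with the help of the recent theorem of Su and Xia \cite{SX} that almost all finite groups are $2$-groups of class two (see also Li and Qiao \cite{LQ}). Our method is limited to characteristic zero, and it leaves open the case of bounded $k$.

\section{Proof of Theorem \ref{thobs}}\label{se2}

We begin by recalling two results from topology. If a finite group $\Gamma$ acts on a space $Y$, write $Y_{h\Gamma}:=E\Gamma\times_\Gamma Y$.

\begin{theorem}[Hopkins, Kuhn and Ravenel {\cite[Theorem C]{HKR}}]\label{thHKR}
There is a localization $C_0$ of $\varinjlim_a E^0(B\Lambda_a)$, faithfully flat over $E^0[1/p]$, such that for every finite group $\Gamma$ and every finite $\Gamma$-complex $Y$ the character map is a natural isomorphism of rings
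\[
C_0\otimes_{E^0}E^0(Y_{h\Gamma})\ \cong\ \Bigl(\prod_\gamma C_0\otimes_{E^0}E^0(Y^\gamma)\Bigr)^{\Gamma}.
\]
Here $\gamma$ runs over the commuting $t$-tuples of elements of $p$-power order in $\Gamma$. When $Y$ is a point, the value at $\gamma$ is obtained by restricting along $\gamma:\Lambda_a\to\Gamma$ for large $a$ and mapping to $C_0$.
\end{theorem}

\begin{theorem}[Greenlees and Sadofsky \cite{GS}, Hovey and Sadofsky \cite{HS}; see \cite{HL}]\label{thTate}
Let $\Gamma\to G$ be a surjection of finite groups with kernel $H$. There is an $E^0(BG)$-linear map $\int:E^0(B\Gamma)\to E^0(BG)$ which commutes with restriction to subgroups of $G$. When $G=1$, it sends the transfer $\operatorname{tr}_1^H(1)$ to $1$.
\end{theorem}

Indeed, the cited results say that the norm map $L_{K(t)}(E\wedge BH_+)\to E^{BH}$ is an equivalence. One composes its inverse with the map induced by $BH\to\mathrm{pt}$ and takes homotopy fixed points under $G$.

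\medskip

All fields in this section contain $\C$, and $\mu_m$ is identified with $\Z/m$ by means of $e^{2\pi i/m}$. Write $\Gal_F$ for the absolute Galois group of $F$. If $\alpha$ is a class of degree $s$ in the mod $p$ cohomology of a group and $g_1,\ldots,g_s$ commute, let $\alpha(g_1,\ldots,g_s)$ be the value of $\alpha$ on the cycle $\sum_{\pi}\operatorname{sgn}(\pi)[g_{\pi(1)}|\cdots|g_{\pi(s)}]$. For a cup product of characters this is a determinant.

An \emph{$s$-place} of $F$ is a valuation $v$, trivial on $\C$, with algebraically closed residue field and with value group $\Z^s$ ordered lexicographically. Its decomposition group is $\Hom(\Z^s,\widehat\Z)$. Let $\sigma_1,\ldots,\sigma_s$ be the standard basis, where $\sigma_s$ generates the inertia group of the coarsening of $v$ of rank one. For $\alpha\in H^s(F,\F_p)$, and for an $s$-form $f$ on $G$ together with a homomorphism $\rho:\Gal_F\to G$, define
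\[
\alpha[v]:=\alpha(\sigma_1,\ldots,\sigma_s),\qquad f[v]:=f(\rho\sigma_1,\ldots,\rho\sigma_s).
\]
The basis is determined up to conjugation and a unipotent substitution, so these values are well defined.

An \emph{$s$-local field} is a field $L=\Omega((y_1))\cdots((y_s))$ with $\Omega$ algebraically closed. It has a standard $s$-place, and we write $\alpha[L]$ and $f[L]$ for the values there. A finite extension $L'$ of $L$ is again $s$-local. The inclusion $\Gal_{L'}\subset\Gal_L$ is given by a triangular integer matrix of determinant $[L':L]$. Hence
\begin{align}
f[L']=[L':L]\,f[L],\qquad (\operatorname{cor}_{L'/L}\alpha)[L]=\alpha[L'].\label{degree}
\end{align}
The second equality says that the transfer for a finite cover of oriented tori preserves the fundamental class.

\begin{lemma}\label{lemrec}
Let $L$ be an $s$-local field and $C$ be a smooth projective connected curve over $L$. Let $\psi$ be an $(s+1)$-form on a finite group $G$, and let $\rho:\Gal_{L(C)}\to G$ be a continuous homomorphism. Then
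\[
\sum_{P}\psi[L(C)_P]=0,
\]
where $P$ runs over the closed points of $C$ and $L(C)_P$ is the completion at $P$.
\end{lemma}

\begin{proof}
Only the branch points of $\rho$ contribute. We use induction on $s$. If $s=0$, then $\psi\circ\rho$ is the Kummer character of a rational function, and the assertion holds because a principal divisor has degree zero.

Let $s\ge1$ and write $L=L_0((y))$. Choose a regular projective model of $C$ over $L_0[[y]]$ on which the reduced special fibre and the closures of the branch points form a divisor $\sum D_i$ with strict normal crossings. The residue field $\kappa$ of a closed point $Q\in D_i$ is $(s-1)$-local. Composing the valuations of $D_i$, of $Q$ on $D_i$ and of $\kappa$, we get an $(s+1)$-place of $L(C)$. Let $c(Q,i)$ be the value of $\psi$ at this place.

If $Q$ lies on $D_i$ only, then $\rho(\sigma_s)=1$ for a suitable choice of the basis, so $c(Q,i)=0$. Suppose that $Q\in D_i\cap D_j$ with $i\neq j$. By Abhyankar's lemma, the fundamental group of the complement of $D_i\cup D_j$ in the completion at $Q$ is the abelian group $\Gal_\kappa\times\widehat\Z^2$. The two places at $Q$ give bases of this group which differ by the exchange of the last two elements. Thus $c(Q,i)=-c(Q,j)$. It follows that $\sum_{Q,i}c(Q,i)=0$.

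Let $D_i$ be a component of the special fibre. After choosing roots of a uniformizer, its decomposition group becomes $\Gal_{L_0(D_i)}\times\widehat\Z$. So $\rho$ gives an element $g\in G$ and a homomorphism $\Gal_{L_0(D_i)}\to C_G(g)$. Apply the induction hypothesis to the curve $D_i$ over $L_0$ and the $s$-form $\psi(-,\ldots,-,g)$ on $C_G(g)$. We get $\sum_Qc(Q,i)=0$.

Each remaining $D_i$ is the closure of a branch point $P$. It has a single closed point $Q$, and $c(Q,i)=\psi[L(C)_P]$. Hence the result.
\end{proof}

From now on let $F=\C(G)$, and let $\rho:\Gal_F\to G$ be the homomorphism defined by the extension $\C(x_g:g\in G)/F$.

\begin{lemma}\label{lemreal}
Suppose that $p\nmid\Tor(G)$ and that $f$ is an admissible $t$-form on $G$. Then there is a class $\alpha\in H^t(F,\F_p)$ such that $\alpha[L]=f[L]$ for every $\C$-embedding of $F$ in a $t$-local field $L$.
\end{lemma}

\begin{proof}
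Step 1. Let $X$ be a smooth projective model of $F$, let $U\subset X$ be a dense open set on which $\rho$ is unramified, and take $x_0\in U(\C)$. Put $m:=\Tor(G)$. Apply the moving lemma for cycles on the smooth projective variety $X_F$ and for the rational equivalences between them, relative to the complement of $U$ (see \cite[Theorem 1.10]{KL}). We find smooth projective curves $C_i$ over $F$, morphisms $\varphi_i:C_i\to X_F$ whose images meet $U_F$, and functions $h_i\in F(C_i)^\times$ whose zeros and poles lie over $U_F$, such that
\begin{align}
\sum_i\varphi_{i*}\operatorname{div}(h_i)=m(\delta-x_0)\label{cycle}
\end{align}
as zero-cycles. Pull back the $G$-cover of $U$ to each $F(C_i)$.

Call a closed point $P\in C_i$ \emph{exterior} if it does not lie over $U_F$. After choosing roots of a uniformizer, such a point gives an inertia element $g_P\in G$ and a homomorphism $\rho_P:\Gal_{F(P)}\to C_G(g_P)$. Represent $\xi_{g_P}$ by a sum of cup products of characters and define
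\[
\alpha:=m^{-1}\sum_i\ \sum_{P\in C_i\ \mathrm{exterior}}\operatorname{cor}_{F(P)/F}\bigl((h_i(P))\cup\rho_P^*\xi_{g_P}\bigr),
\]
where $(h_i(P))$ is the Kummer class.

\medskip
Step 2. Let $\chi:G\times\F_p\to\F_p$ be the second projection, and regard $f$ as a form on $G\times\F_p$. Then
\[
\psi(g_0,\ldots,g_t):=\sum_{j=0}^t(-1)^j\chi(g_j)\,f(g_0,\ldots,\widehat{g_j},\ldots,g_t)
\]
is a $(t+1)$-form on $G\times\F_p$. Let $L\supset F$ be $t$-local. We apply Lemma \ref{lemrec} to each component of $(C_i)_L$, using the $G$-cover and the Kummer character of $h_i$.

At a point $P'$ over $U_L$, the last basis element maps to $(1,\operatorname{ord}_{P'}h_i)$. The contribution of $P'$ is therefore $(-1)^t\operatorname{ord}_{P'}(h_i)\,f[L(P')]$. The cover is split over $x_0$. So, by (\ref{degree}) and (\ref{cycle}), these contributions add up to $(-1)^tm\,f[L]$.

At a point $P'$ above an exterior point $P$, the last basis element maps to $(g_P,0)$. By (\ref{adm}) the contribution is
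\[
(-1)^{t-1}\bigl((h_i(P))\cup\rho_P^*\xi_{g_P}\bigr)[L(P')].
\]
By (\ref{degree}) and the base change formula for corestriction, these contributions add up to $(-1)^{t-1}m\,\alpha[L]$. The total is zero, whence $\alpha[L]=f[L]$.
\end{proof}

Let $\PP$ be the projective closure of the regular representation. Let $F'/F$ be a finite Galois extension containing $\C(\PP)$, with group $\Gamma$, and let $H:=\ker(\Gamma\to G)$. Let $Y$ be a $\Gamma$-equivariant projective resolution of the normalization of $\PP$ in $F'$, with the map $\pi:Y\to\PP$.

\begin{lemma}\label{lemsplit}
There is an $E^0(BG)$-linear map $r:E^0(Y_{h\Gamma})\to E^0(BG)$ with $r(1)=1$.
\end{lemma}

\begin{proof}
Since $E$ is complex oriented, there is a Gysin map $\pi_*:E^0(Y_{h\Gamma})\to E^0(\PP_{h\Gamma})$. Following it by restriction to the origin, which is a fixed point of $\PP$, we get an $E^0(B\Gamma)$-linear map $\tau:E^0(Y_{h\Gamma})\to E^0(B\Gamma)$.

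The group $H$ acts trivially on the connected space $\PP$. Hence, in computing the restriction of $\tau(1)$ to $BH$, we may replace the origin by a general point of $\PP$. Such a point is a regular value of $\pi$, and its fibre is a single free $H$-orbit. Thus this restriction is $\operatorname{tr}_1^H(1)$.

By Theorem \ref{thTate}, the element $u:=\int\tau(1)\in E^0(BG)$ restricts to $1$ on a point. Since $BG$ is connected, $u$ is a unit. Define $r:=u^{-1}\int\circ\,\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thobs}]
Step 1. Take $\alpha$ as in Lemma \ref{lemreal}. Choose $F'$ so large that $\alpha$ is inflated from a class in $H^t(\Gamma,\F_p)$, which we also denote by $\alpha$. Let $\gamma=(\gamma_1,\ldots,\gamma_t)$ be a commuting tuple in $\Gamma$ with image $\bar\gamma$ in $G$. We claim that
\begin{align}
\alpha(\gamma)=f(\bar\gamma)\qquad\text{whenever } Y^\gamma\neq\emptyset.\label{fixed}
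\end{align}

The completed local ring at a fixed point is $\C[[z_1,\ldots,z_l]]$, where $\gamma_i(z_j)=e^{2\pi \sqrt{-1}\,a_{ij}}z_j$ for some positive rational numbers $a_{ij}$. Let $c_1,\ldots,c_l$ be indeterminates, let $\Omega$ be an algebraic closure of $\C(c_1,\ldots,c_l)$, and put $L=\Omega((y_1))\cdots((y_t))$. The substitution
\[
z_j\ \longmapsto\ c_j\,y_1^{a_{1j}}\cdots y_t^{a_{tj}}
\]
is well defined because the $a_{ij}$ are positive, and it is injective because the $c_j$ are independent. It embeds $F'$ in $\overline L$ so that $\sigma_i$ induces $\gamma_i$. Hence $F\subset L$, and (\ref{fixed}) is the equality $\alpha[L]=f[L]$.

\medskip
Step 2. For $c\in\F_p$ let $\omega(c)\in C_0$ be the image of $w(c\theta)\in E^0(B\Lambda_a)$. Since $\varinjlim_aH^t(\Lambda_a,\F_p)=\F_p\theta$, for any $\gamma$ as in Theorem \ref{thHKR} we have $\gamma^*\alpha=\alpha(\gamma)\theta$ when $a$ is large. So the character of $w(\alpha)\in E^0(B\Gamma)$ is $\gamma\mapsto\omega(\alpha(\gamma))$.

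By Theorem \ref{thHKR} there is an element $\eta\in C_0\otimes E^0(BG)$ with character $\omega\circ f$. By (\ref{fixed}) and Theorem \ref{thHKR} again, $\eta$ and $1\otimes w(\alpha)$ have the same image in $C_0\otimes E^0(Y_{h\Gamma})$. Applying $1\otimes r$, we find that
\[
\eta=1\otimes x,\qquad\text{where } x:=r(w(\alpha))\in E^0(BG).
\]

\medskip
Step 3. Let $\iota:\Lambda_a\to G$ be a homomorphism and put $c=f(\iota e_1,\ldots,\iota e_t)$. Both $\iota^*x$ and $w(c\theta)$ have the character $\gamma\mapsto\omega(c\det\gamma)$. Since $E^0(B\Lambda_a)$ is a free $E^0$-module, the two elements are equal.
\end{proof}

\section{Isotropic subspaces : proof of Theorem \ref{thrandom}}\label{se3}

Throughout this section let $V:=\mathcal F_d/\Phi_d\cong\F_p^d$ and $n:=d+k$. The commutator subgroup of $\mathcal F_d$ is $\bigwedge^2V\subset\Phi_d$. Let $b$ be the restriction of $\beta$ to $\bigwedge^2V$. A subspace $W\subset V$ is \emph{isotropic} if $b(\bigwedge^2W)=0$, that is, if its inverse image in $G_\beta$ is abelian.

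Call an isotropic $t$-dimensional subspace $W$ \emph{separated} if, for every non-zero $v\in W$, there is an alternating $(t-1)$-linear form on $V/\langle v\rangle$ which is non-zero on $W/\langle v\rangle$ and vanishes on $W'/\langle v\rangle$ for every other isotropic $t$-space $W'$ containing $v$.

Let $\kappa$ be the residue field of $E^0$, and let $\overline E$ be the corresponding $2$-periodic Morava $K$-theory, so that $\overline E{}^0=\kappa$. We need the following result.

\begin{theorem}[Ravenel and Wilson \cite{RW}; see {\cite[Sections 2 and 3]{HL}} for all primes]\label{thRW}
The module $E^0(K(\F_p,t))$ is free of rank $p$ and maps onto $\overline E{}^0(K(\F_p,t))$. The cup product map $B(\Z/p)^t\to K(\F_p,t)$ is non-zero on reduced $\overline E$-cohomology.
\end{theorem}

\begin{theorem}\label{thbound}
For each prime $p$ and each $t\ge2$ there is an integer $M$ with the following property. If $p\nmid\Tor(G_\beta)$, then $V$ has at most $\binom{n+M}{M}$ separated subspaces of dimension $t$.
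\end{theorem}

\begin{proof}
The inflation map $\overline E{}^0(B\Lambda_1)\to\overline E{}^0(B\Lambda_2)$ is injective, because $\overline E{}^0(B\Lambda_2)$ is free over $\overline E{}^0(B\Lambda_1)$. By Theorem \ref{thRW} we may therefore choose $w$ such that $w(0)=0$ and the image of $w(\theta)$ in $\overline E{}^0(B\Lambda_2)$ is non-zero. Choose $M$ such that this image is non-zero on the $M$-skeleton of $B\Lambda_2$. This $M$ depends only on $p$ and $t$.

Write $G=G_\beta$. For each separated $W$ fix a basis, and let $\det_W$ be the determinant in this basis. For a commuting tuple in $G$ with images $v_1,\ldots,v_t$ in $V$, define
\[
f_W(g_1,\ldots,g_t):=
\begin{cases}
\det_W(v_1,\ldots,v_t), &\text{if } v_1,\ldots,v_t\in W,\\
0, &\text{otherwise.}
\end{cases}
\]
This function is alternating and invariant under conjugation. If $v_1\notin W\setminus\{0\}$, then (\ref{adm}) holds with $\xi_{g_1}=0$. If $v_1\in W\setminus\{0\}$, then (\ref{adm}) holds with a multiple of the form on $V/\langle v_1\rangle$ given by the definition, because $v_1,\ldots,v_t$ span an isotropic subspace. In particular $f_W$ is a homomorphism in each variable on the centralizer of the others. Thus $f_W$ is an admissible $t$-form. Let $x_W\in E^0(BG)$ be the element given by Theorem \ref{thobs}.

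Since the exponent of $G$ divides $p^2$, the basis of each separated $W'$ lifts to a homomorphism $\iota_{W'}:\Lambda_2\to G$. We have $\iota_{W'}^*x_W=w(\theta)$ if $W'=W$, and $\iota_{W'}^*x_W=0$ otherwise. Hence the $x_W$ have linearly independent images in the $\overline E$-cohomology of the $M$-skeleton of $BG$. By the Atiyah--Hirzebruch spectral sequence for $BG$, their number is at most $\sum_{i\le M}\dim H^i(G,\F_p)$.

Finally, the Lyndon--Hochschild--Serre spectral sequences of a central series show that the Poincar\'e series of a group of order $p^n$ is bounded coefficientwise by $(1-T)^{-n}$. So the above sum is at most $\binom{n+M}{M}$.
\end{proof}

Theorem \ref{thbound} also gives explicit examples for every $t\ge2$. Let $q=p^t$, and let $G$ be the group of block unitriangular matrices over $\F_q$ with diagonal blocks of sizes $l,1,1$. Here $V=\F_q^l\oplus\F_q$ and $b((x,y),(x',y'))=xy'-x'y$. If $y\neq0$, then $(x,y)$ is orthogonal only to its $\F_q$-multiples. So there are at least $q^l$ separated $t$-spaces, while $n=t(2l+1)$. Hence $p\mid\Tor(G)$ for all large $l$.

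\begin{lemma}\label{lemrandom}
Let $t\ge3$, assume $(\ref{range})$, and let $b:\bigwedge^2V\to\F_p^k$ be a uniformly random linear map. With probability tending to $1$, there are at least $\frac14p^{\varepsilon tk/2-t^2}$ separated $t$-spaces.
\end{lemma}

\begin{proof}
Step 1. Let $Z$ be the number of isotropic $t$-spaces. Its expectation $\mu$ satisfies
\[
\mu\ \ge\ p^{t(d-t)-k\binom t2}\ \ge\ p^{\varepsilon tk/2-t^2}.
\]

Let $S\subset V$ be a subspace of bounded dimension, and condition on the restriction of $b$ to $\bigwedge^2S$. Note that $\bigwedge^2W'\cap\bigwedge^2S=\bigwedge^2(W'\cap S)$ for any subspace $W'$. Hence, for $1\le j\le t-1$, the expected number of isotropic $t$-spaces $W'$ with $\dim(W'\cap S)=j$ is $O(p^{\nu_j})$, where
\[
\nu_j:=(t-j)d-k\Bigl(\binom t2-\binom j2\Bigr)=\frac{t-j}{2}\bigl(2d-(t+j-1)k\bigr).
\]
By (\ref{range}), this expected number is
\begin{align}
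O(1)\quad\text{if } j=1,\qquad O(p^{-k/2})\quad\text{if } 2\le j\le t-1.\label{expect}
\end{align}

If $W\cap W'=0$, the events that $W$ and $W'$ are isotropic are independent. So (\ref{expect}) shows that $Z$ has variance $O(\mu)$. Thus $Z\ge\mu/2$ with probability tending to $1$.

\medskip
Step 2. Fix an integer $R$, and condition on a given $t$-space $W$ being isotropic. Call $W$ \emph{crowded} if more than $R$ other isotropic $t$-spaces meet $W$ non-trivially. By (\ref{expect}) this has probability at most $C'/R$, where $C'$ does not depend on $R$.

A \emph{star} consists of a non-zero vector $v\in W$ and $t$-spaces $W_0=W,W_1,\ldots,W_s$ containing $v$, such that the sum of the $W_i/\langle v\rangle$ is direct. By repeated use of (\ref{expect}) with $j=1$, the expected number of stars with $s\le R$ and all $W_i$ isotropic is bounded in terms of $R$. Call $W$ \emph{degenerate} if, for some such star, there is a further isotropic $t$-space $W'\ni v$ with $\dim(W'\cap S)\ge2$, where $S=\sum W_i$. We claim that this has probability $o(1)$.

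For $W'\not\subset S$, use (\ref{expect}). There are boundedly many $W'\subset S$ for each star. Given that the $W_i$ are isotropic, such a $W'$ is isotropic with probability at most $p^{-k}$, unless $\bigwedge^2W'\subset\sum\bigwedge^2W_i$. In the latter case every decomposable element of $\bigwedge^2(W'/\langle v\rangle)$ lies in $\bigoplus_i\bigwedge^2(W_i/\langle v\rangle)$. Since ranks add in a direct sum, it lies in one summand. Thus every plane of $W'/\langle v\rangle$ lies in some $W_i/\langle v\rangle$. As $t-1\ge2$, the planes through a fixed non-zero vector cover $W'/\langle v\rangle$, and they all lie in the same summand. Hence $W'=W_i$, which was excluded. This proves the claim.

\medskip
Step 3. Suppose that $W$ is neither crowded nor degenerate. Then, for each non-zero $v\in W$, all the isotropic $t$-spaces containing $v$ form a star. So there is a projection $V/\langle v\rangle\to W/\langle v\rangle$ killing the other members of the star. Pulling back a determinant along it, we see that $W$ is separated.

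The expected number of isotropic $t$-spaces which are not separated is therefore at most $(C'/R+o(1))\mu$. By Markov's inequality, this number exceeds $\mu/4$ with probability at most $4C'/R+o(1)$. Since $R$ is arbitrary, the lemma follows from Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thrandom}]
A uniformly random linear map $\beta:\Phi_d\to\F_p^k$ is surjective with probability tending to $1$, and its restriction $b$ is uniformly distributed. By (\ref{range}), the lower bound in Lemma \ref{lemrandom} is exponential in $n$. It exceeds $\binom{n+M}{M}$ for large $d$. Apply Theorem \ref{thbound}.
\end{proof}

\section{Using the enumeration of $p$-groups}\label{se4}

In this section we deduce Theorem \ref{thmain} from Theorem \ref{thrandom} and the following result.

\begin{theorem}[Su and Xia \cite{SX}]\label{thSX}
For each prime $p$, the proportion of groups of order $p^n$ which have nilpotency class two tends to $1$ as $n\to\infty$. The proportion of groups of order at most $N$ which have order $2^{\lfloor\log_2N\rfloor}$ tends to $1$ as $N\to\infty$.
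\end{theorem}

Write $D:=\binom{d+1}{2}$. The group $\mathcal G:=GL_d(\F_p)\times GL_k(\F_p)$ acts on the set $\mathcal S$ of surjections $\Phi_d\to\F_p^k$. By Higman \cite{Hi} (see also \cite[Chapter 4]{BNV}), its orbits correspond bijectively to the isomorphism classes of the groups $G_\beta$. Note that $|\mathcal G|\asymp p^{d^2+k^2}$. Below, $c$ denotes a positive constant which may change from line to line.

\begin{lemma}\label{lemorbit}
Suppose that $0.4d\le k\le0.7d$ and that $d$ is large. Then a $\mathcal G$-stable subset $\mathcal S'\subset\mathcal S$ consists of at most $(|\mathcal S'|+p^{kD-cd^2})/|\mathcal G|$ orbits.
\end{lemma}

\begin{proof}
By the orbit counting formula, it suffices to show that the elements $(g,h)\neq1$ have at most $p^{kD-cd^2}$ fixed points in total. If $g=1$, there are none. Suppose that $g\ne1$, and let $\sigma$ be the least rank of $g-\lambda$ on $\Phi_d\otimes\overline\F_p$ for $\lambda\in\overline\F_p$. Putting $h$ in triangular form, we see that the solutions of $\beta g=h\beta$ form a space of dimension at most $k(D-\sigma)$.

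Let $m\le4$ be maximal such that there are vectors $v_1,\ldots,v_m\in V$ with $v_1,gv_1,\ldots,v_m,gv_m$ linearly independent. The image of $(g-\lambda)(v_i\wedge v)$ in $\bigwedge^2(V/\langle v_1,\ldots,v_m\rangle)$ is $gv_i\wedge gv$. Hence $\sigma\ge m(d-2m)$.

\medskip
Case 1. $m=4$. These elements contribute at most $p^{d^2+k^2+kD-4k(d-8)}$, which is at most $p^{kD-cd^2}$.

\medskip
Case 2. $m\le3$. Let $U$ be the span of the $v_i$ and the $gv_i$. By maximality, $gv\in U+\langle v\rangle$ for all $v\notin U$. So $g-\lambda$ maps a complement of $U$ into $U$ for some $\lambda\in\F_p$, and it has rank at most $12$ on $V$. There are only $p^{O(d)}$ such $g$.

If $m\ge1$, then $\sigma\ge d-2$. If $m=0$, then $g$ is a scalar $\lambda\neq1$. It acts by $\lambda^2$ on $\bigwedge^2V$ and by $\lambda$ on $\Phi_d/\bigwedge^2V$, so $\sigma\ge d$. The contribution of this case is at most $p^{O(d)+k^2+kD-k(d-2)}\le p^{kD-cd^2}$.
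\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain}]
By Theorem \ref{thSX}, part (ii) follows from part (i), and in part (i) we may restrict to groups of class at most two. Let $T$ be the number of such groups of order $p^n$. For a group with minimal number of generators $d$, put $k=n-d$ and
\[
\phi(d):=kD-d^2-k^2 .
\]
Counting the groups $G_\beta$, we get $T\ge c\,p^{\phi(d)}$ whenever $d\ge n/2$ and $n$ is large. In particular $T\ge p^{2n^3/27-O(n^2)}$.

\medskip
Step 1. Let $G$ have class at most two. Write $A=G/G'$, $B=G'$ and $|A|=p^{d+j}$. There are $p^{O(n)}$ choices for the abelian groups $A$ and $B$, and $|H^2(A,B)|\le|B|^D$. So there are at most $p^{(k-j)D+O(n)}$ groups with given $d$ and $j$.

If $d\notin[0.6n,0.7n]$, this is at most $p^{(2/27-c)n^3}$. If $d\in[0.6n,0.7n]$ and $j\ge4$, it is at most $p^{\phi(d)-cn^2}$, because $4D\ge2d^2$ and $k\le2d/3$. All these groups together number $o(T)$. From now on assume that $d\in[0.6n,0.7n]$ and $j\le3$.

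\medskip
Step 2. Suppose that $1\le j\le3$. Let $\Phi$ be the Frattini subgroup of $G$, and put $Q=[\Phi,G]\Phi^p$. The group $[\Phi,G]=B^p$ is a quotient of $p\bigwedge^2A$, so its order is at most $p^3$. The abelian group $\Phi/B^p$ has the elementary abelian subgroup $B/B^p$ of index $p^j$. Hence $|Q|=p^i$ with $i\le6$.

We have $G/Q\cong G_\beta$ for a surjection $\beta:\Phi_d\to\F_p^{k-i}$. The abelianization of $G/Q$ is not elementary abelian, so $\beta$ is not surjective on $\bigwedge^2V$. Such maps form a proportion at most $p^{k-\binom d2}$ of all linear maps. By Lemma \ref{lemorbit}, there are at most $p^{\phi(d)-iD-cn^2}$ possibilities for $G/Q$.

Fix a presentation of $G/Q$ as a quotient of the free nilpotent group of class two and rank $d$. Then $G$ is a quotient of the same group, and its kernel is obtained from the kernel for $G/Q$ by passing $i$ times to a normal subgroup of index $p$. Every subgroup of this free nilpotent group is generated by $D$ elements. So there are at most $p^{iD}$ possibilities for $G$ once $G/Q$ is given. Thus the groups with $1\le j\le3$ also number $o(T)$.

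\medskip
Step 3. If $j=0$, then $\Phi=G'$ is central and elementary abelian, so $G\cong G_\beta$ for some $\beta\in\mathcal S$. By Lemma \ref{lemorbit} there are $O(p^{\phi(d)})$ such groups. A direct computation gives
\[
\phi(d+1)-\phi(d)=\frac{d+3}{2}\,(2k-d-4)+3 .
\]
Hence, if $|d-2k|>10$, one of $\phi(d\pm1)$ exceeds $\phi(d)$ by at least $d/2$. These values of $d$ contribute $o(T)$ groups.

\medskip
Step 4. There remain boundedly many values of $d$, all with $|d-2k|\le10$. For large $n$ they satisfy (\ref{range}) with $t=4$, $\varepsilon=1/2$ and $C=20$. By Theorem \ref{thrandom}, the set of $\beta\in\mathcal S$ with $p\nmid\Tor(G_\beta)$ has $o(p^{kD})$ elements. By Lemma \ref{lemorbit} it gives $o(p^{\phi(d)})=o(T)$ isomorphism classes. This completes the proof.
\end{proof}

\end{document}
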